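# Gromov elliptic domains, and a subelliptic manifold that is not elliptic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a compact set in a connected Stein manifold $X$ of dimension at least two. We prove that $X\setminus K$ is elliptic, subelliptic or weakly subelliptic exactly when it is Oka and $K$ is finite. An arbitrary domain in a Stein manifold is elliptic exactly when it is Oka and is obtained from a Stein domain by removing an analytic set of codimension at least two. This answers a question of Kusakabe. It also yields a domain in $\mathbb C^3$ that is subelliptic but not elliptic. No such domain exists in a Stein surface.

## 1. Introduction

A *spray* on a complex manifold $\Omega$ is a holomorphic map $s:E\to\Omega$ from a holomorphic vector bundle over $\Omega$, with $s(0_x)=x$. Write $ds_x:E_x\to T_x\Omega$ for its fibre derivative at $0_x$. A family of sprays *dominates* at $x$ if the images of these derivatives span $T_x\Omega$. The manifold is

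- *elliptic* if one spray dominates everywhere [Gro];
- *subelliptic* if finitely many sprays dominate everywhere [F1];
- *weakly subelliptic* if on each compact set some finite family of sprays dominates.

Each property implies the next, and the last implies the Oka property [F3, §5.6]. A *domain* is a connected open set.

### Previous results

Andrist, Shcherbina and Wold [ASW, Theorem 1.1] proved the following for a compact set $K$ in a Stein manifold $X$ with $\dim X\ge3$. If $X\setminus K$ is elliptic, then $K$ has finitely many accumulation points. If $X\setminus K$ is subelliptic and smoothly bounded, then $K$ is empty. Building on this, Kusakabe found the first nonelliptic Oka manifolds [K1]. He also proved that $X\setminus K$ is Oka if $X$ has the density property and $K$ is holomorphically convex [K2].

The strongest general obstruction known to me is in [K3]. There Kusakabe proves that every elliptic domain $\Omega$ in a complex manifold is *meromorphically pseudoconvex*: near each boundary point, it becomes Stein after removing a hypersurface of poles of meromorphic functions. He deduces that a domain $\Omega=\operatorname{int}\overline\Omega$ in a Stein manifold is elliptic if and only if it is Oka and Stein. He also shows that $\mathbb C^2\setminus\overline{\mathbb B^2}$ and $\mathbb C^2\setminus\mathbb R^2$ are not elliptic. He asks whether every elliptic domain in a Stein manifold has a complete Kähler metric [K3, Problem 1.4]. Meromorphic pseudoconvexity imposes no restriction on the complement of a closed subset of a hyperplane in $\mathbb C^n$.

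In the other direction, an Oka manifold is elliptic if it is Stein [Gro], projective [FL], or weakly pseudoconvex with a positive line bundle [KM]. Ellipticity and subellipticity are equivalent in the algebraic category [KZ]. To my knowledge, it has remained open whether they are equivalent in the holomorphic category.

### New results

**Theorem A.** *Let $X$ be a connected Stein manifold with $\dim X\ge2$, and let $K\subset X$ be compact. The following are equivalent:*

1. *$X\setminus K$ is elliptic;*
2. *$X\setminus K$ is subelliptic;*
3. *$X\setminus K$ is weakly subelliptic;*
4. *$K$ is finite and $X\setminus K$ is Oka.*

If $X=\mathbb C^n$, or more generally if $X$ has the density property, then by [K2] condition (4) just says that $K$ is finite.

**Theorem B.** *Let $\Omega$ be a domain in a complex manifold $X$.*

1. *If $\Omega$ is elliptic, then $\Omega=\widetilde\Omega\setminus A$, where $\widetilde\Omega\subset X$ is a locally Stein domain and $A\subset\widetilde\Omega$ is a closed analytic set of codimension at least two, possibly empty.*
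2. *If $X$ is Stein, then $\Omega$ is elliptic if and only if it is Oka and has this form. In that case $\Omega$ has a dominating spray on a trivial bundle, and a complete Kähler metric.*

Part (1) implies the main theorem of [K3]: locally, remove the zeros of a function vanishing on $A$. Part (2) answers [K3, Problem 1.4].

**Theorem C.** *If $\dim X=2$, the conclusion of Theorem B(1) holds for every weakly subelliptic domain. Hence the three notions of ellipticity coincide for domains in Stein surfaces.*

**Theorem D.** *The domain*
$$\Omega_0=\mathbb C^3\setminus\Big(\big(\{(0,0)\}\times\mathbb C\big)\cup\{(1/j,0,0):j\in\mathbb Z\setminus\{0\}\}\Big)$$
*is subelliptic but not elliptic. So is $\Omega_0\times\mathbb C^k$ for every $k\ge1$.*

### Method

The bundle of a spray need not extend across the complement of the domain. We extend the Taylor coefficients of the spray instead.

Fixing finitely many coefficients and taking symmetric functions of the others is the device of [K3, Lemma 3.1], which was inspired by [KM]. In Section 3 we let the fixed values vary. This gives a space, algebraic along the fibres over the envelope of holomorphy, on which all the coefficients are defined. Using arcs in this space, we show that an elliptic domain is, locally in the envelope, a countable union of constructible sets. Baire's theorem then shows that its complement is analytic.

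## 2. Tools and a reduction

Analytic sets are closed unless stated otherwise. We use the following classical results.

**Envelopes of holomorphy** [JP]. Let $G\subset\mathbb C^n$ be a domain with envelope $\rho:Y\to\mathbb C^n$. Thus $Y$ is a connected Stein manifold containing $G$ as an open subset.

- **(E1)** For each compact $L\subset Y$ there is a compact $L'\subset G$ with $\sup_L|h|\le\sup_{L'}|h|$ for all $h\in\mathcal O(Y)$.
- **(E2)** The envelope of $G\times\mathbb C^d$ is $Y\times\mathbb C^d$.
- **(E3)** Meromorphic functions on $G$ extend meromorphically to $Y$ [KS].
- **(E4)** Every nonempty hypersurface of $Y$ meets $G$, because its complement is Stein.
- **(E5)** (Dloussky [Dl]; [JP, Theorem 3.4.8].) If $D\subsetneq G$ is analytic, then the envelope of $G\setminus D$ is $Y\setminus\widetilde D$. Here $\widetilde D$ is a hypersurface, possibly empty, with $\widetilde D\cap G\subset D$.

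**Constructible sets** [Ło, Chapters IV and V]. A subset of a complex manifold is *constructible* if it is locally a finite Boolean combination of analytic sets. Its closure is analytic, and it contains a dense open subset of that closure. Its image under a proper holomorphic map is constructible (Chevalley–Remmert).

**Removable singularities** [Ch, Si]. Let $M$ be a complex manifold.

- **(R1)** (Shiffman.) If $L\subset M$ is closed and has zero length, then the closure of an analytic curve in $M\setminus L$ is analytic in $M$.
- **(R2)** (Thullen–Remmert–Stein.) Let $H\subset M$ and $D\subset M\setminus H$ be hypersurfaces. If $\overline D$ is analytic near some point of each irreducible component of $H$, then $\overline D$ is analytic in $M$.

**Rouché's theorem.** Let holomorphic maps $h_i$ from a domain in $\mathbb C^n$ to $\mathbb C^n$ converge locally uniformly to $h$. If $h^{-1}(p)$ has an isolated point, then $p$ is a value of $h_i$ for all large $i$.

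### Notation for Sections 2–7

Let $\Omega$ be a domain in an $n$-dimensional manifold $X$. Let $U\subset X$ be a coordinate ball and $G$ a component of $\Omega\cap U$. Let $\rho:Y\to U$ be the envelope of $G$, and put
$$B=Y\setminus G.$$
A *chart* is an open set $O\Subset Y$ that $\rho$ maps biholomorphically onto a ball. We use $\rho$ as coordinates on $O$.

**Lemma 2.1.** *Let $s:E\to\Omega$ be a spray, $O$ a chart, $x\in O\cap G$, and $\phi:\mathbb C^k\to E_x$ a linear map. Suppose the Taylor series of $t\mapsto s(\phi t)$ converges on a polydisc about $0$ to a map $h$ with values in $O$. Then $h$ has values in $O\cap G$.*

*Proof.* By the identity theorem, $\rho\circ h=s\circ\phi$ as maps to $X$. The image is a connected subset of $\Omega\cap U$, so it lies in $G$. The inclusion $G\subset Y$ therefore gives a second lift of $\rho\circ h$. It agrees with $h$ at $0$, hence everywhere. ∎

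**Lemma 2.2.** *If $B$ is analytic in $Y$ for all choices of $U$ and $G$, then $\Omega$ has the form in Theorem B(1).*

*Proof.* By (E4), $B$ has codimension at least two. The local biholomorphism $\rho$ is injective on the dense open set $G$, so it is injective. Regard $Y$ as a domain in $U$. Then $Y\cap\Omega=G$, because $G$ is dense in $Y$ and closed in $\Omega\cap U$.

Let $\widetilde\Omega$ be the set of points of $X$ near which $X\setminus\Omega$ is empty or analytic of codimension at least two. Put $A=\widetilde\Omega\setminus\Omega$. If $G'$ is a component of $\widetilde\Omega\cap U$, then $G=G'\setminus A$ is a component of $\Omega\cap U$. By the first paragraph, its envelope satisfies $G\subset Y\subset G'$. Every holomorphic function on $Y$ extends to $G'$ by Riemann's theorem. Since $Y$ is Stein, $Y=G'$. Thus $\widetilde\Omega\cap U$ is Stein. ∎

## 3. A finite model for the Taylor coefficients

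Let $\pi:P\to G$ be a holomorphic vector bundle. Let $f=(f_j)_{j\ge1}$ be holomorphic functions on $P$, not all zero, such that

- $f_j$ is a homogeneous polynomial of degree $k_j\ge1$ on each fibre;
- $\sup_j|f_j|^{1/k_j}$ is locally bounded.

The Taylor coefficients of a spray have these two properties, by Cauchy's estimates. Let $J$ be a polynomial in finitely many variables with $J(f)\not\equiv0$.

**Proposition 3.1.** *There exist*

- *an integer $d\ge1$ and a linear $\mathbb C^*$-action on $\mathbb C^d$ with positive weights,*
- *holomorphic maps $\Phi=(\pi,F):P\to G\times\mathbb C^d$ and $u:P\to\mathbb C$,*
- *polynomials $0\ne\Delta\in\mathcal O(Y)[c]$ and $Q\in\mathcal O(Y)[c,T]$, where $c\in\mathbb C^d$ and $T\in\mathbb C$,*

*and holomorphic functions $g=(g_j)$ on*
$$W=\{(x,c,T)\in Y\times\mathbb C^d\times\mathbb C:\ \Delta(x,c)\ne0,\ Q(x,c,T)=0\}$$
*with the following properties.*

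- **(M1)** *The functions $Q_T=\partial Q/\partial T$ and $J(g)$ have no zeros on $W$. The projection $W\to\{\Delta\ne0\}$ is a finite unbranched covering.*
- **(M2)** *The function $\sup_j|g_j|^{1/k_j}$ is locally bounded. Over any chart $O$, each $g_j$ is the restriction of an element of $\mathcal O(O)[c,T,1/\Delta]$.*
- **(M3)** *The map $\Phi$ is a submersion outside a proper analytic set. We have $Q(\Phi,u)\equiv0$, and $f=g(\Phi,u)$ wherever $\Delta(\Phi)\ne0$.*
- **(M4)** *There is a $\mathbb C^*$-invariant analytic set $D\subsetneq G\times\mathbb C^d$ such that the part $W'$ of $W$ over $(G\times\mathbb C^d)\setminus D$ lies in the image of $(\Phi,u)$.*

These properties persist if $\Delta$ is replaced by a nonzero multiple. We write $x(w)\in Y$ for the base point of $w\in W$.

*Proof.* **Step 1: finite sets of coefficient sequences.** Let $d$ be the largest rank, along the fibres of $\pi$, of a finite subfamily of $f$. Choose a subfamily $F$ of $d$ functions attaining this rank. Use their degrees as weights, so that $\Phi=(\pi,F)$ is equivariant. Let $P^0$ be the set where $\Phi$ is a submersion.

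By maximality of $d$, every $f_j$ is locally constant on the fibres of $\Phi|_{P^0}$. Each such fibre is a smooth Zariski open subset of an affine algebraic set given by $d$ equations of fixed degrees. By Bézout's inequality, the number of its components is uniformly bounded. Hence the sets of sequences
$$\mathcal A(y)=f\big(P^0\cap\Phi^{-1}(y)\big),\qquad y\in G\times\mathbb C^d,$$
are finite and of bounded cardinality. Let $m\ge1$ be the maximal cardinality, and put $D=\{y:\#\mathcal A(y)<m\}$. This set is $\mathbb C^*$-invariant.

For a linear form $\lambda$ in finitely many terms of a sequence, let $V_\lambda$ be the set of $y$ for which $\lambda$ takes $m$ distinct values on $\mathcal A(y)$. Near a point of $V_\lambda$, choose sections $\phi_1,\dots,\phi_m$ of $\Phi|_{P^0}$ through representatives of these values. By maximality of $m$,
$$\mathcal A(y)=\{f(\phi_1(y)),\dots,f(\phi_m(y))\}\tag{3.1}$$
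nearby. In particular, $V_\lambda$ is open. It is also the projection of
$$\{(y,\phi_1,\dots,\phi_m):\ \phi_i\in P^0,\ \Phi(\phi_i)=y,\ \lambda(f(\phi_i))\text{ pairwise distinct}\}.\tag{3.2}$$
This set is given by fibrewise polynomial conditions in the pullback of $P^{\oplus m}$ to $G\times\mathbb C^d$. So it is constructible in the projective completion of that bundle. Thus $V_\lambda$ is constructible, and its closed complement is analytic. The set $D$ is the intersection of these complements. Hence $D$ is a proper analytic set.

**Step 2: symmetric functions.** Let $q$ be a polynomial in the terms of $m$ sequences, invariant under permuting the sequences. Evaluating $q$ on $\mathcal A(y)$ gives a function $q^\sharp$, holomorphic off $D$ by (3.1).

Add the equation for the value of $q$ to (3.2). This shows that the graph of $q^\sharp$ over a nonempty $V_\lambda$ is constructible in $G\times\mathbb C^d\times\mathbb P^1$. Its closure is analytic, so $q^\sharp$ is meromorphic on $G\times\mathbb C^d$. By (E2), (E3) and (E5), $q^\sharp$ extends meromorphically to $Y\times\mathbb C^d$. The extension is holomorphic off a hypersurface $\widetilde D$ that does not depend on $q$.

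The hypersurface $\widetilde D$ is invariant. Indeed, by (E4), each of its irreducible components contains a hypersurface component of $D$. The latter is invariant because $\mathbb C^*$ is connected.

Give the $j$-th term of a sequence weight $k_j$. Every $q$ is a finite sum of homogeneous symmetric polynomials, and $q^\sharp$ is homogeneous when $q$ is. Since the weights are positive, homogeneous holomorphic functions on $Y\times\mathbb C^d$ belong to $\mathcal O(Y)[c]$.

Given finitely many homogeneous $q$, Cartan's Theorem A provides a nonzero holomorphic function that vanishes on $\widetilde D$ and clears the denominators of the corresponding $q^\sharp$. Averaging over the unit circle shows that its homogeneous parts do the same. So we may take it to be a homogeneous polynomial $\Delta_0$.

For any homogeneous $q$ and any chart $O$, the function $\Delta_0^kq^\sharp$ is holomorphic near $\overline O\times\{0\}$ for large $k$. By homogeneity it is a polynomial in $c$ over $O$. Therefore
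$$q^\sharp\in\mathcal O(O)[c,1/\Delta_0]\quad\text{for every }q.\tag{3.3}$$

**Step 3: the model.** Fix $\lambda$ with $V_\lambda\ne\emptyset$, and put $u=\lambda(f)$. Define
$$Q=\Delta_0\prod_{a\in\mathcal A(y)}(T-\lambda(a)),\qquad \Delta_1=\Delta_0\prod_{a\in\mathcal A(y)}J(a),$$
$$R_j=\Delta_0\sum_{a\in\mathcal A(y)}a_j\prod_{a'\in\mathcal A(y)\setminus\{a\}}(T-\lambda(a')).$$
Extend these as in Step 2, choosing $\Delta_0$ so that $Q$ and $\Delta_1$ are polynomials over $\mathcal O(Y)$.

We have $\Delta_1\ne0$. Otherwise $J(f\circ\phi_i)\equiv0$ for one of the sections in (3.1). Since $f=f\circ\phi_i\circ\Phi$ near the image of that section, this would force $J(f)\equiv0$.

Put
$$\Delta=\Delta_0\,\Delta_1\operatorname{Res}_T(Q,Q_T),\qquad g_j=R_j/Q_T.$$
The resultant is nonzero because $V_\lambda\ne\emptyset$. If $y\in(G\times\mathbb C^d)\setminus D$ and $\Delta(y)\ne0$, then the points of $W$ over $y$ are $(y,\lambda(a))$ with $a\in\mathcal A(y)$, and $g(y,\lambda(a))=a$. This gives (M4), and (M3) follows by the identity theorem.

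The identity theorem also shows that the product of $J(g)$ over a fibre of $W\to\{\Delta\ne0\}$ equals $\Delta_1/\Delta_0$. With the choice of $\Delta$, this gives (M1).

The resultant lies in the ideal $(Q,Q_T)$. So on $W$ the function $1/Q_T$ is a polynomial divided by $\Delta$. With (3.3), this proves the second part of (M2).

Finally, on each compact subset of $(G\times\mathbb C^d)\setminus D$, (3.1) bounds the coefficients of $R_j$ by $L^{k_j}$, with $L$ independent of $j$. By (E1) and (E5), such bounds also hold on compact subsets of $(Y\times\mathbb C^d)\setminus\widetilde D$. This proves the first part of (M2). ∎

## 4. The complement is small

Call a set *small* if it lies in a countable union of locally closed complex submanifolds of positive codimension. Small sets have empty interior.

**Proposition 4.1.** *If $\Omega$ is weakly subelliptic, then $B$ is small. If moreover $n=2$, then $B$ lies in an analytic curve in $Y$.*

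*Proof.* Choose sprays $s_i:E_i\to\Omega$ for $1\le i\le n$, with repetitions allowed, whose derivatives supply a basis of the tangent space at some point of $G$, one vector each. On $P=\bigoplus_iE_i|_G$, expand
$$s_i(te_i)=\pi(e)+\sum_{k\ge1}f_{i,k}(e)t^k .$$
Apply Proposition 3.1 to the components of the $f_{i,k}$, with $J(f)=\det(f_{1,1},\dots,f_{n,1})$. Choose $c_1\in\mathbb C^d$ so that
$$H=\{x\in Y:\Delta(x,c_1)=0\},\qquad D_1=\{x\in G:(x,c_1)\in D\}$$
are proper analytic subsets of $Y$ and $G$, respectively.

Near any $p_0\in Y\setminus H$, choose a holomorphic lift $w(x)\in W$ of $(x,c_1)$. Put
$$\sigma_i(x,t)=x+\sum_{k\ge1}g_{i,k}(w(x))t^k.$$
By (M2), these maps are holomorphic near $(p_0,0)$, with values in a chart. By (M1), the vectors $v_i(x)=\partial_t\sigma_i(x,0)$ form a basis. By (M3), (M4) and Lemma 2.1, $\sigma_i(x,t)\in G$ whenever $x\in G\setminus D_1$.

Let $\psi_i(\cdot,t)$ be the local inverse of $\sigma_i(\cdot,t)$. Then $\partial_t\psi_i(p,0)=-v_i(p)$. For $(p,t)$ near $(p_0,0)$ we have
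$$p\in B\ \Longrightarrow\ \psi_i(p,t)\in B\cup D_1.\tag{4.1}$$

Let $B^*$ be the set of points of $Y\setminus H$ having no neighbourhood in which $B$ is small. It is closed in $Y\setminus H$ and contained in $B$. Since $D_1$ is small and $\psi_i(\cdot,t)$ is locally biholomorphic, (4.1) shows that $p\in B^*$ implies $\psi_i(p,t)\in B^*$. The map
$$(t_1,\dots,t_n)\mapsto\psi_n(\cdots\psi_1(p_0,t_1)\cdots,t_n)$$
is locally biholomorphic at $0$. Hence $B^*$ is also open. Since $Y\setminus H$ is connected and meets $G$, the set $B^*$ is empty. By second countability, $B$ is small.

Now let $n=2$. We first show that $B\setminus H$ is countable. Otherwise there are a smooth local curve $M$ and a point $p_0\in M\setminus H$ such that every neighbourhood of $p_0$ contains uncountably many points of $B\cap M$. Choose $i$ with $v_i(p_0)$ transverse to $M$. The restriction of $\psi_i$ to $M\times\mathbb C$ is biholomorphic near $(p_0,0)$. So by (4.1), $B\cup D_1$ contains uncountably many disjoint embedded discs.

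But $B\cup D_1$ is covered by countably many points and smooth local curves. Each disc meets one of these curves in an uncountable set, and so contains an open piece of it. These pieces are disjoint, which contradicts second countability.

Let $D_2$ be the one-dimensional part of $D_1$. By (R1), the closure of $D_2\setminus H$ in $Y\setminus H$ is analytic. By (R2) and (E4), its closure $H_1$ in $Y$ is analytic. The set $(B\cup D_1)\setminus(H\cup H_1)$ is countable. If $B$ had a point $p_0$ outside $H\cup H_1$, then by (4.1) this countable set would contain a nonconstant disc $t\mapsto\psi_1(p_0,t)$. Hence $B\subset H\cup H_1$. ∎

## 5. Arcs in the model

Fix data as in Proposition 3.1 and a chart $O$. We construct countably many constructible families of arcs along which no $g_j$ has a pole. The lifting arguments are forms of the Hensel–Tougeron lemma.

Fix integers $\mu,\nu\ge0$ and $\ell\ge\max(2\mu,\nu)$. Consider polynomial arcs
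$$b(\tau)=(y_b(\tau),T_b(\tau))\in\mathbb C^{n+d}\times\mathbb C$$
of degree at most $\ell$, with $y_b(0)\in O\times\mathbb C^d$. They form a space $O\times\mathbb C^N$. We write $x(b)\in O$ for the base point. A *polynomial* on this space is a polynomial on $\mathbb C^N$ with coefficients in $\mathcal O(O)$.

Let $S$ be the set of $b$ whose orders at $\tau=0$ satisfy
$$\operatorname{ord}\Delta(y_b)=\nu,\qquad\operatorname{ord}Q_T(y_b,T_b)=\mu,\qquad\operatorname{ord}Q(y_b,T_b)>2\mu.\tag{5.1}$$
Let $\delta_1(b)$ be the coefficient of $\tau^\nu$ in the first series, and $\delta_2(b)$ the coefficient of $\tau^\mu$ in the second. Put $\delta=\delta_1\delta_2$. Then $S$ is given by polynomial equations together with $\delta\ne0$.

For $b\in S$ and $z\in\mathbb C^{n+d}$, put $y_{b,z}=y_b+\tau^{\ell+1}z$. Replacing $y_b$ by $y_{b,z}$ changes neither (5.1) nor $\delta_1,\delta_2$. Taylor's formula gives
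$$\tau^{-2\mu-1}Q(y_{b,z},T_b+\tau^{\mu+1}\eta)=q_0(\tau)+q_1(\tau)\eta+\tau\eta^2q_2(\tau,\eta),$$
where the $q_i$ are holomorphic and $q_1(0)=\delta_2(b)\ne0$. By the implicit function theorem there is a unique holomorphic germ
$$T_{b,z}\equiv T_b\pmod{\tau^{\mu+1}}\quad\text{with}\quad Q(y_{b,z},T_{b,z})=0.$$
The arc $\gamma_{b,z}=(y_{b,z},T_{b,z})$ lies in $W$ for small $\tau\ne0$.

The Taylor coefficients of $T_{b,z}$ are computed recursively, dividing only by $\delta_2$. By (M2), each Laurent coefficient of $g_j\circ\gamma_{b,z}$ is therefore a polynomial in $(b,z)$ divided by a power of $\delta(b)$. Define
$$C=C_{\ell\mu\nu}=\{b\in S:\ g_j\circ\gamma_{b,z}\text{ has no pole at }0\text{ for all }j\text{ and all }z\}.$$
For $b\in C$, let $g_j^0(b)$ be the value of $g_j\circ\gamma_{b,0}$ at $\tau=0$.

**Lemma 5.1.**

1. *The set $C$ is a difference of two analytic subsets of $O\times\mathbb P^N$. On $C$, each $g_j^0$ is a polynomial divided by a power of $\delta$.*
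2. *For each $\phi_0\in P$ over $O\cap G$ there are $\ell,\mu,\nu$ and $b\in C_{\ell\mu\nu}$ with $x(b)=\pi(\phi_0)$ and $g^0(b)=f(\phi_0)$.*
3. *Let $\zeta\mapsto b_\zeta\in C$ be a holomorphic disc, possibly constant. Then $\gamma(\zeta,z,\tau)=\gamma_{b_\zeta,z}(\tau)$ is holomorphic on a polydisc about $0$. For fixed $\zeta$ and $\tau\ne0$, it is a local biholomorphism into $W$ as a function of $z$. The functions $g_j\circ\gamma$ extend holomorphically to the polydisc, and $|g_j\circ\gamma|\le L^{k_j}$ there for some constant $L$.*

*Proof.* (1) The set $C$ is defined by $\delta\ne0$ and by the vanishing of a family of polynomials. After homogenization, their common zero set is analytic in $O\times\mathbb P^N$. Removing the hyperplane at infinity and the zeros of $\delta$ gives $C$. The statement about $g_j^0$ was shown above.

(2) Work in a local trivialization of $P$. Choose an arc $\phi(\tau)$ with $\phi(0)=\phi_0$ such that, for small $\tau\ne0$, the map $\Phi$ is a submersion at $\phi(\tau)$ and $\Delta(\Phi(\phi(\tau)))\ne0$. Put
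$$\nu=\operatorname{ord}\Delta(\Phi\circ\phi),\qquad\mu=\operatorname{ord}Q_T(\Phi\circ\phi,u\circ\phi).$$
Both are finite, by (M1) and (M3). The Jacobian matrix of $\Phi$ along $\phi$ has a meromorphic right inverse $M(\tau)$. Let $e\ge0$ bound its pole order, and take $\ell=2e+2\mu+\nu$. Let $b$ be the Taylor polynomial of degree $\ell$ of $(\Phi,u)\circ\phi$. Then $b\in S$.

Given $z$, we solve $\Phi\circ\phi_z=y_{b,z}$ in the form $\phi_z=\phi+\tau^{\ell+1}M(\tau)\eta(\tau)$. Since $2(\ell+1-e)\ge\ell+2$, the equation becomes
$$\eta+\tau R(\tau,\eta)=\tau^{-\ell-1}(y_{b,z}-\Phi\circ\phi).$$
Here $R$ is holomorphic near $\{0\}\times\mathbb C^{n+d}$, and the right side is holomorphic. The implicit function theorem gives a solution.

Since $\ell-e\ge\mu$, we have $\phi_z\equiv\phi\pmod{\tau^{\mu+1}}$. Uniqueness of $T_{b,z}$ gives $u\circ\phi_z=T_{b,z}$. By (M3), $g_j\circ\gamma_{b,z}=f_j\circ\phi_z$. This is holomorphic at $0$, with value $f_j(\phi_0)$.

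(3) The map $\gamma$ is holomorphic by the implicit function theorem with parameters. Along $\gamma$, the function $\Delta$ is $\tau^\nu$ times a unit. So on a small closed polydisc of radius $r$, we have $\gamma\in W$ whenever $\tau\ne0$. For fixed $\zeta$ and $\tau\ne0$, the projection of $\gamma$ to $O\times\mathbb C^d$ is an invertible affine function of $z$. This gives the local biholomorphism.

By the definition of $C$, the Laurent series of $g_j\circ\gamma$ in $\tau$ has no negative terms. The bound holds on the compact set $|\tau|=r$ by (M2). It holds on the whole polydisc by the maximum principle. ∎

We use this lemma as follows. Let $s:E\to\Omega$ be a spray and let $P=\operatorname{Hom}(\mathbb C^k,E|_G)$. Let $f$ consist of the components of the coefficients in
$$s(\phi t)=\pi(\phi)+\sum_{|\alpha|\ge1}f_\alpha(\phi)t^\alpha.\tag{5.2}$$
For a disc $b_\zeta$ as in (3), the map
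$$\Psi(\zeta,z,\tau,t)=x\big(\gamma(\zeta,z,\tau)\big)+\sum_{|\alpha|\ge1}g_\alpha\big(\gamma(\zeta,z,\tau)\big)t^\alpha$$
is holomorphic on a small polydisc about $0$, with values in $O$. By (M3), (M4) and Lemma 2.1, on this polydisc
$$\tau\ne0\ \text{ and }\ \gamma(\zeta,z,\tau)\in W'\quad\Longrightarrow\quad\Psi(\zeta,z,\tau,t)\in G\ \text{ for all }t.\tag{5.3}$$

## 6. Proof of Theorem B(1)

Let $s$ be a dominating spray on $\Omega$. Use (5.2) with $k=n$, and let $J$ be the determinant of the linear part. By Proposition 4.1, $G$ is dense in $Y$. Hence $W'$ is dense in $W$.

Fix a chart $O$ and put
$$G_{\ell\mu\nu}=\{x(b):\ b\in C_{\ell\mu\nu},\ J(g^0(b))\ne0\}.$$
These sets are constructible in $O$, by Lemma 5.1(1) and the Chevalley–Remmert theorem. We claim that
$$O\cap G=\bigcup_{\ell,\mu,\nu}G_{\ell\mu\nu}.\tag{6.1}$$

Over each point of $O\cap G$, domination gives some $\phi_0$ with $J(f(\phi_0))\ne0$. So Lemma 5.1(2) gives the inclusion $\subset$.

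Conversely, let $b\in C_{\ell\mu\nu}$ with $J(g^0(b))\ne0$, and form $\Psi$ for the constant disc $b$. The map $t\mapsto\Psi(0,0,0,t)$ is locally biholomorphic at $0$ and sends $0$ to $x(b)$. By Lemma 5.1(3) and the density of $W'$, there is a sequence $(z_i,\tau_i)\to0$ with $\tau_i\ne0$ and $\gamma(0,z_i,\tau_i)\in W'$. By (5.3), the maps $\Psi(0,z_i,\tau_i,\cdot)$ have values in $G$. Rouché's theorem gives $x(b)\in G$. This proves (6.1).

Let $Z$ be the smallest analytic subset of $O$ containing $B\cap O$. Suppose that $Z\cap G\ne\emptyset$. By (6.1) and Baire's theorem, the closure of some $Z\cap G_{\ell\mu\nu}$ has interior in $Z$. By constructibility, $G_{\ell\mu\nu}$ itself contains a nonempty open subset of $Z$. Then $\overline{Z\setminus G_{\ell\mu\nu}}$ is an analytic set that contains $B\cap O$ and is strictly smaller than $Z$. This is a contradiction.

Thus $B\cap O=Z$ for every chart, so $B$ is analytic. Lemma 2.2 completes the proof. ∎

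## 7. Proof of Theorem C

Let $n=2$ and let $\Omega$ be weakly subelliptic. By Proposition 4.1, $B$ lies in a curve $H\subset Y$. By Lemma 2.2, it suffices to show that $B$ is discrete.

**Claim.** *If $Z$ is an irreducible curve in a chart $O$ and $Z$ meets $G$, then $B\cap Z$ is discrete in $O$.*

*Proof.* Let $\kappa\in\mathcal O(O)$ be a reduced equation of $Z$. Choose a spray $s$ with $d\kappa\circ ds_x\ne0$ at some point $x\in Z\cap G$. This then holds at uncountably many such points. Use (5.2) with $k=1$ and $J=1$. Here $g_1$ denotes the $\mathbb C^2$-valued coefficient of $t$.

We first shrink $W$. Let $D'$ be the union of the hypersurface components of $D$. By (R2) and (E4), the set $D'\cup(H\times\mathbb C^d)$ is analytic in $Y\times\mathbb C^d$. It is invariant, so some nonzero element of $\mathcal O(Y)[c]$ vanishes on it. Multiply $\Delta$ by this element. Now
$$x(W)\subset G,\quad\text{and }W\setminus W'\text{ is analytic of codimension at least two in }W.\tag{7.1}$$

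Consider the countably many sets
$$\{b\in C_{\ell\mu\nu}:\ x(b)\in Z,\ d\kappa_{x(b)}(g_1^0(b))\ne0\}.$$
Each is a difference $A_1\setminus A_2$ of analytic sets in some $O\times\mathbb P^N$. By Lemma 5.1(2), their projections cover an uncountable subset of $Z$. So for one of them, $A_1$ has an irreducible component $A_1'$ such that $C'=A_1'\setminus A_2$ has uncountable projection $x(C')$. This projection is constructible, and $Z$ is an irreducible curve. Hence $Z\setminus x(C')$ is discrete in $O$. It remains to show that $x(C')\subset G$.

Suppose $p\in x(C')\cap B$. Since $C'$ is irreducible and $x$ is nonconstant on it, there is a holomorphic disc $b_\zeta$ in $C'$ with $x(b_0)=p$ and $x(b_\zeta)$ nonconstant. Form $\Psi$ for this disc. Near $0$, the function $\kappa(\Psi(\zeta,0,0,t))$ is $t$ times a unit. Thus $(0,0)$ is an isolated solution of $\Psi(\zeta,0,0,t)=p$. By Rouché's theorem, for some small $\tau\ne0$ the analytic set
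$$\Sigma=\{(\zeta,z,t):\Psi(\zeta,z,\tau,t)=p\}$$
is nonempty. Its components have codimension at most two.

By (5.3), $\Sigma\subset M\times\mathbb D$, where $\mathbb D$ is the $t$-disc and
$$M=\{(\zeta,z):\gamma(\zeta,z,\tau)\notin W'\}.$$
By (7.1) and Lemma 5.1(3), $M$ is analytic of codimension at least two. So $\Sigma$ contains a whole irreducible component of $M\times\mathbb D$. In particular it contains a point with $t=0$. This gives $p\in x(W)\subset G$, a contradiction. ∎

Let $H_0$ be an irreducible component of $H$, and consider the preimage of $B$ in the normalization of $H_0$. At an accumulation point of this preimage, the Claim shows that the corresponding local branch of $H_0$ lies in $B$. So the set of accumulation points is open as well as closed. By (E4) it is not the whole normalization, and hence it is empty. Therefore $B$ is discrete.

The last sentence of Theorem C follows from Theorem B(2), which we prove next. ∎

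## 8. Proof of Theorem B(2)

We use Forstnerič's Oka principle with jet interpolation [F2, Theorem 1.4(C)]:

> Let $\mathcal Z\to M$ be a holomorphic submersion onto a Stein manifold. Suppose it is a holomorphic fibre bundle with Oka fibre over each stratum of an analytic stratification. If a continuous section is holomorphic near an analytic set $M'$, then some holomorphic section agrees with it to any given finite order along $M'$.

**Proposition 8.1.** *Let $Y$ be a connected Stein manifold and let $A\subsetneq Y$ be analytic. If $\Omega=Y\setminus A$ is Oka, then it has a dominating spray on a trivial bundle.*

*Proof.* We adapt Gromov's argument for Stein manifolds [Gro, 3.2.A], using a deformation to the normal cone of the diagonal.

Embed $Y$ in a Euclidean space, and let $r$ be a holomorphic retraction of a neighbourhood onto $Y$ [DG]. For small $v\in T_xY$, put $\exp_xv=r(x+v)$. On a neighbourhood $\mathcal U\subset TY$ of the zero section, $(x,v)\mapsto(x,\exp_xv)$ is an open embedding.

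Let $0\ne h\in\mathcal O(Y)$ vanish on $A$. Put $\mathcal Z_1=\{h\ne0\}\times\Omega$. Let $\mathcal Z_2$ be the set of $(x,v)\in TY$ such that $h(x)^2v\in\mathcal U$ and
$$h(x)=0\quad\text{or}\quad\exp_x(h(x)^2v)\notin A.$$
This set contains the zero section, and it is open. Indeed, near a point with $h(x)=0$ we have
$$h\big(\exp_x(h(x)^2v)\big)=h(x)+O(|h(x)|^2),$$
which is nonzero whenever $h(x)$ is nonzero and small.

Glue $\mathcal Z_2$ to $\mathcal Z_1$ over $\{h\ne0\}$ by the open embedding $(x,v)\mapsto(x,\exp_x(h(x)^2v))$. The resulting space $\mathcal Z$ is Hausdorff: two points over the same base point lie in a common $\mathcal Z_i$, and other pairs are separated by the projection to $Y$.

This projection is a submersion. Over $\{h\ne0\}$ it is trivial with fibre $\Omega$. Over $\{h=0\}$ it is the restriction of $TY$. So it is a stratified bundle with Oka fibres. The second projection on $\mathcal Z_1$ and the map $\exp_x(h(x)^2v)$ on $\mathcal Z_2$ together define a holomorphic map $\beta:\mathcal Z\to Y$.

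Choose holomorphic vector fields $V_1,\dots,V_N$ spanning $TY$, and pull $\mathcal Z$ back to $Y\times\mathbb C^N$. Near $Y\times\{0\}$, the formula
$$(x,t)\mapsto\sum_it_iV_i(x)\in\mathcal Z_2$$
defines a holomorphic section. Retracting $t$ radially onto a small ball, with radius continuous in $x$, gives a continuous global section with the same germ. The Oka principle gives a holomorphic section with the same first jet along $Y\times\{0\}$.

Composing with $\beta$, we obtain $s_h:Y\times\mathbb C^N\to Y$ with
$$s_h(x,0)=x,\qquad\partial_{t_i}s_h(x,0)=h(x)^2V_i(x).$$
If $h(x)\ne0$, then $s_h(x,\cdot)$ has values in $\Omega$. If $h(x)=0$, it is constantly equal to $x$. Thus $s_h$ restricts to a spray on $\Omega$ that dominates where $h\ne0$.

Since $Y$ is Stein, $A$ is the common zero set of finitely many nonzero functions $h_1,\dots,h_k$. The composition
$$(x,t^1,\dots,t^k)\mapsto s_{h_k}(\cdots s_{h_1}(x,t^1)\cdots,t^k)$$
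is a dominating spray on $\Omega$. ∎

A locally Stein domain in a Stein manifold is Stein [DG]. So Theorem B(1) and Proposition 8.1 give the equivalence in Theorem B(2), together with the statement about trivial bundles. The complete Kähler metric exists by Grauert's theorem that the complement of an analytic set in a Stein manifold carries one [Gra]. ∎

## 9. Proof of Theorem A

Proposition 8.1 gives (4)⇒(1), and (1)⇒(2)⇒(3) is clear. Assume (3). Then $X\setminus K$ is Oka, and we must show that $K$ is finite.

By Liouville's theorem, no component of $X\setminus K$ is relatively compact in $X$. A connected Stein manifold of dimension at least two has one end. So $X\setminus K$ is connected.

**Dimension two.** Theorem C gives $X\setminus K=\widetilde\Omega\setminus A$, with $\widetilde\Omega$ Stein and $A$ discrete. By Hartogs' theorem, $\widetilde\Omega=X$. Hence $K=A$ is finite.

**Dimension at least three.** Let $\widehat K$ be the holomorphic hull of $K$. Its complement is connected. For any spray $s:E\to X\setminus K$, we use three extension results.

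- The bundle $E|_{X\setminus\widehat K}$ extends to a vector bundle $\widetilde E$ on the complement of a finite subset of $\widehat K$ [ASW, Theorem 1.2].
- The restriction of $s$ over $X\setminus\widehat K$ extends to a holomorphic map $\tilde s:\widetilde E\to X$ [ASW, Theorem 3.3(i)].
- In dimension at least three, a vector bundle extends as a coherent sheaf across isolated points [FG, Si]. So $\widetilde E$ extends to a coherent sheaf $\mathcal E$ on $X$.

The identity theorem gives $\tilde s(0_x)=x$. By Hartogs' theorem, the fibre derivative of $\tilde s$ extends to a morphism $\mathcal E\to TX$.

Choose an open set $V\Subset X$ containing $\widehat K$, and finitely many sprays $s_i$ that dominate on $\partial V$. The support of the cokernel of $\bigoplus_i\mathcal E_i\to TX$ meets $V$ in a compact analytic set, which is finite. So there is a finite set $F$ such that the $\tilde s_i$ are defined and dominate at every point of $V\setminus F$.

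Suppose $K$ is infinite. Embed $X$ in $\mathbb C^N$. Choose nonconstant one-variable polynomials $q_i$ such that $q=(q_1(z_1),\dots,q_N(z_N))$ vanishes on $F$. The map $q$ has finite fibres. So the maximum of the Euclidean norm $\|q\|$ on $K$ is positive, and it is attained at a point $p\in K\setminus F$. It is also the maximum on $\widehat K$. By the maximum principle, $q$ is constant on every holomorphic disc in $\widehat K$ centred at $p$. Hence every such disc is constant.

Choose $i$ and a local section $e$ of $\widetilde E_i$ with $d\tilde s_i(e(p))\ne0$. Put $\sigma(x,t)=\tilde s_i(te(x))$. The implicit function theorem gives a disc $\psi(t)$ with
$$\sigma(\psi(t),t)=p,\qquad\psi(0)=p,\qquad\psi'(0)\ne0.$$
If $\psi(t)\notin\widehat K$, then $\sigma(\psi(t),t)\in X\setminus K$, which is impossible. So this nonconstant disc lies in $\widehat K$, a contradiction. ∎

## 10. Proof of Theorem D

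Use coordinates $(w,z)\in\mathbb C^2\times\mathbb C$. Put $M=\mathbb C^2\setminus\{0\}$ and $\Lambda=\{(1/j,0):j\in\mathbb Z\setminus\{0\}\}$. Then
$$\Omega_0=(M\times\mathbb C)\setminus(\Lambda\times\{0\}).$$

**The domain is not elliptic.** Otherwise $\Omega_0=\widetilde\Omega\setminus A$ as in Theorem B. The Stein domain $\widetilde\Omega$ contains the complement of two lines in $\mathbb C^3$, so it equals $\mathbb C^3$. Thus $\mathbb C^3\setminus\Omega_0$ is analytic. But it meets the $w_1$-axis in a proper subset with an accumulation point. This is a contradiction.

**The domain is subelliptic.** We use an explicit case of Serre's construction of rank two bundles. Glue the trivial bundles over $\{w_1\ne0\}$ and $\{w_2\ne0\}$, with fibre coordinates $\xi$ and $\eta$ respectively, by
$$\eta_1=\xi_1,\qquad\eta_2=\sin(\pi/w_1)\,\xi_1+w_2\,\xi_2.$$
The determinant is $w_2$, so this defines a rank two bundle on $M$. The function $\lambda=\eta_2$ is a global holomorphic linear form on it. It vanishes identically on the fibre over $w$ exactly when $w\in\Lambda$.

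Let $E$ be the pullback of this bundle to $\Omega_0$. Put
$$s(e)=(w,z+\lambda(e)),\qquad e\in E_{(w,z)}.$$
If $w\notin\Lambda$, the whole line $\{w\}\times\mathbb C$ lies in $\Omega_0$. If $w\in\Lambda$, then $s(e)=(w,z)$. So $s$ is a spray on $\Omega_0$.

For a $2\times2$ matrix $L$, the map $\theta_L(w,z)=(e^{zL}w,z)$ is an automorphism of $\Omega_0$ that fixes every point with $z=0$. Let $s_L$ be the spray obtained by conjugating $s$ with $\theta_L$. At a point $(w,0)\in\Omega_0$ we have $w\notin\Lambda$, so the image of $ds_L$ is the line spanned by $(Lw,1)$. Let $L$ run through the zero matrix and the four matrix units. Since $w\ne0$, these five sprays dominate at every point of $\Omega_0\cap\{z=0\}$.

Finally, consider
$$\big((w,z),L,t\big)\mapsto(e^{zL}w,\,e^tz),\qquad(L,t)\in\mathbb C^{2\times2}\times\mathbb C.$$
For each $(L,t)$, this map fixes the points with $z=0$ and preserves $M\times\mathbb C^*$. So it is a spray on $\Omega_0$. It dominates wherever $z\ne0$. Hence six sprays dominate everywhere on $\Omega_0$.

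For $\Omega_0\times\mathbb C^k$, add the spray of translations in the last factor. The proof of nonellipticity is unchanged. ∎
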